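\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\e}{\epsilon}
\title{\textbf{Spontaneous anisotropy in conformal aggregation\\ regularised above the particle scale}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the rotation-invariant Laplacian growth model ALE$(0,\eta)$ started from the unit disk. Its known non-circular small-particle limits require a regularisation $\sigma$ far smaller than the particles, so that the growth rule singles out one special point of a single particle. We take $\sigma\sim A\sqrt{c\log c^{-1}}$, which is much larger than the particle size $\sqrt c$, so that no individual particle has a noticeable effect on the growth rule. We show that, for every sufficiently large fixed $\eta$, the cluster converges to a disk with one straight slit in a uniformly distributed direction. The symmetry is broken by a large deviation, which develops into a stable finger.
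\end{abstract}

\textbf{Key words}: Planar random growth; scaling limits; symmetry breaking; anisotropic growth.

\section{Introduction}

A basic question about Laplacian growth is how an isotropic rule, started from an isotropic seed, can produce an anisotropic cluster. The effect is plain in simulations of diffusion-limited aggregation and dielectric breakdown, but there are few models in which it can be proved. In this paper we prove it for a conformal model whose growth rule cannot resolve individual particles.

Let $\Delta=\{|z|>1\}$. For $c>0$ let $f_{(c)}:\Delta\to\Delta\setminus(1,1+d(c)]$ be the slit map with $f_{(c)}(z)\sim e^cz$ at infinity. The slit has length $d(c)\sim2\sqrt c$ as $c\to0$. Given angles $\theta_n$, put
\[
f_n(z)=e^{i\theta_n}f_{(c)}(e^{-i\theta_n}z),\qquad \Phi_n=f_1\circ\dots\circ f_n,\qquad K_n=\mathbb C\setminus\Phi_n(\Delta),
\]
with $\Phi_0(z)=z$. In the aggregate Loewner evolution ALE$(0,\eta)$ of \cite{STV}, the conditional density of $\theta_{n+1}$ is proportional to
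\[
|\Phi_n'(e^{\sigma+i\theta})|^{-\eta}.
\]
For $\eta>0$ this favours the exposed parts of the cluster. The parameter $\sigma>0$ is the resolution at which the rule sees the boundary. The small-particle limit is the limit $c\to0$ with $n(t)=\lfloor t/c\rfloor$ particles.

\subsection{Previous work}

Hastings and Levitov \cite{HL} predicted a transition from circular to non-circular growth, which in this family corresponds to $\eta=1$. Hastings \cite{H} argued that related models become one-dimensional for large exponents.

The circular side is well understood. For $\eta=0$ the limit is a disk \cite{NT}. Norris, Silvestri and Turner \cite{NST1,NST2} proved the same for $\eta<1$ and $\sigma\ge c^{1/2-\e}$, and for $\eta=1$ under a stronger condition. They also found that the linearised dynamics is unstable for $\eta>1$. Very strong regularisation hides this instability \cite{JST2}.

Anisotropic limits have been obtained in two ways. The first is to build the anisotropy into the angles, as in the model AHL$(\nu)$ of \cite{JST1}. For that model Liddle and Turner \cite{LT} showed that a microscopic fluctuation at an unstable point is amplified until it decides the macroscopic harmonic measure flow. Our starting point is to ask for such an amplification in the shape of an isotropic model.

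The second way is to make $\sigma$ extremely small. Sola, Turner and Viklund \cite{STV} proved convergence to a slit for $\eta>1$ and $\sigma\le c^{\gamma}$, with $\gamma=\gamma(\eta)>5/4$. In their regime the first particle fixes the direction, and every later particle attaches to its predecessor. With several initial slits and smaller $\sigma$, Higgs \cite{Hi2} obtained the Laplacian path model of \cite{CM}. For very negative $\eta$ and tiny $\sigma$ he obtained SLE$_4$ \cite{Hi1}. All these arguments use singularities of $\Phi_n'$ created by single particles, which are invisible once $\sigma\ge\sqrt c$. To our knowledge no non-circular limit from the disk has been established in that range.

\subsection{Overview of the main result and physical interpretation}

The following result is proved as Theorem \ref{main}.

\begin{theorem*}
For every $A>0$ there is an $\eta_0$ with the following property. Fix $\eta\ge\eta_0$ and $T>0$, and let $c\to0$ with $\sigma\sim A\sqrt{c\log c^{-1}}$. Then there is a uniformly distributed angle $\vartheta=\vartheta_c$ such that, for every $r>1$,
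\[
\sup_{t\le T}\ \sup_{|z|\ge r}\big|\Phi_{n(t)}(z)-e^{i\vartheta}f_{(t)}(e^{-i\vartheta}z)\big|\to0
\]
in probability. For each $t\le T$, the Hausdorff distance from $K_{n(t)}$ to the closed unit disk with the slit $e^{i\vartheta}(1,1+d(t)]$ attached tends to $0$ in probability.
\end{theorem*}

At this regularisation the limit therefore changes from a disk at $\eta=0$ to a slit at large $\eta$. The mechanism is collective, since one particle changes the attachment density only by a factor $1+O(1/\log c^{-1})$.

At first the particles fall almost uniformly. At a few places of width $\sigma$, a large deviation brings together enough of them to make a self-reinforcing bump, which we call a germ. A germ grows into a blunt finger. The finger receives particles on both sides of its tip, and even a very small persistent bias would curl it up long before it became macroscopic. We exclude this by showing that, in a suitable moving frame, the law of the next particle is a strict contraction of the past, with constant close to $4/(3\sqrt3)$. Finally the fingers race, and exactly one becomes visible.

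The proof uses both ends of the range of $\sigma$. The large deviation that makes a germ must occur somewhere on the circle, while those that would split a finger must not occur at all. We do not treat $\sigma\asymp\sqrt c$, or $\sigma=c^\gamma$ with $\gamma<1/2$, or $\eta$ close to $1$.

We borrow three general ideas: McShane's Lipschitz extension \cite{McS}, concentration through contracting couplings as in \cite{DGW}, and Rubin's use of exponential holding times to break ties in urn models \cite{D}.

The paper is arranged as follows. Section \ref{s2} sets up the Loewner flow and lists six conditions at whose failure the process is stopped. Section \ref{s3} treats nucleation and Section \ref{s4} the tip of a finger. Section \ref{s5} shows that one finger is selected, and Section \ref{s6} completes the proof.

\section{The Loewner flow and its germs}\label{s2}

This section fixes the notation and the structure of the argument. Put
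\[
L=\log\sigma^{-1},\quad \tau=2c/\sigma^2,\quad a=\tau L,\quad b=\eta\tau,\quad V=\sqrt{2a\eta},\quad m=V/\eta,\quad N=m/\tau .
\]
Then $a\to A^{-2}$, $bN=V$ and $NV=2L$. For large $\eta$, $V$ is large and $m$ is small. For fixed $\eta$, $\tau\to0$. We ignore integer parts, and write whp for ``with probability tending to $1$ as $c\to0$''.

\subsection{The rescaled flow}

We measure lengths in units of $\sigma$ and say that each particle has \emph{mass} $\tau$. Let $\xi_s=-\theta_n/\sigma$ for $(n-1)\tau\le s<n\tau$. The maps $F_{n\tau}(w)=\Phi_n(e^{-i\sigma w})$ are interpolated by Loewner's equation
\[
\partial_sF_s(w)=-F_s'(w)\,g(w-\xi_s),\qquad g(u)=\frac\sigma2\cot\frac{\sigma u}2=\sum_{j\in\mathbb Z}\frac1{u-2\pi j/\sigma}.
\]
The value $F_s(w_s)$ is constant along \emph{characteristics} $\dot w_s=g(w_s-\xi_s)$. Unless stated otherwise, we consider characteristics only while their height $\im w_s$ lies in $[1/2,\sigma^{-2}]$. Put $p(u)=\sum_j|u-2\pi j/\sigma|^{-2}$ and $U_s=\log|F_s'|-\log\sigma-\sigma$, so that $U_0(w)=\sigma(\im w-1)$. Then
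\begin{equation}\label{flow}
\begin{gathered}
\frac d{ds}U_s(w_s)=-\re g'(w_s-\xi_s),\qquad \frac d{ds}\log\im w_s=-p(w_s-\xi_s),\\
|g'|\le p,\qquad |g(u)-g(u')|\le\tfrac12|u-u'|\,(p(u)+p(u')).
\end{gathered}
\end{equation}
The \emph{influence} of a set of particles on a characteristic is the integral of $p(w_s-\xi_s)$ over their time intervals. By Koebe's distortion theorem,
\begin{equation}\label{koebe}
|(F_s''/F_s')^{(j)}(w)|\le C(\im w)^{-1-j},\qquad j=0,1,2,\quad \im w\le1/\sigma .
\end{equation}

Suppose that $\partial_sf=f'X$ and $\partial_s\tilde f=\tilde f'\tilde X$. Put $Y=X-\tilde X$, $Q=f''/f'$ and $\tilde Q=\tilde f''/\tilde f'$. Let $u_r$ be the backward characteristic, $du_r/dr=X_{s-r}(u_r)$ with $u_0=u$. Differentiation along it gives
\begin{equation}\label{duh}
\log\frac{f_s'}{\tilde f_s'}(u)=\log\frac{f_{s-r}'}{\tilde f_{s-r}'}(u_r)+\int_0^r(Y\tilde Q+Y')_{s-q}(u_q)\,dq .
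\end{equation}

We also run a \emph{clock}. Particles arrive instantaneously, at position $x$, at rate
\[
\tau^{-1}e^{v(x)}dx,\qquad v(x)=-\eta U(x+i).
\]
The jump chain is ALE$(0,\eta)$. For predictable $h\ge0$,
\begin{equation}\label{expm}
\exp\Big(\sum_{\text{particles}}h-\iint(e^h-1)\,\tau^{-1}e^v\Big)\quad\text{is a supermartingale},
\end{equation}
where the integral is over position and clock time. By \eqref{koebe}, $|v'|\le C\eta$. So the total rate within distance $1$ of $x$ is at least $e^{v(x)}/(C\eta\tau)$.

\subsection{Germs and the stopping time}

We choose constants in the order $\e,\gamma,\e_1,\ell_*,\rho,\delta,\eta$. The first two are small absolute constants. Each later one is sufficiently small, or for $\ell_*$ and $\eta$ sufficiently large, in terms of $A$ and its predecessors. We then let $c\to0$. Constants $C$ and $O(\cdot)$ are absolute unless a subscript indicates otherwise. Put
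\[
K=\delta^{-3},\qquad \ell_1=\sigma^{-\gamma/100},\qquad \ell_2=\sigma^{-\gamma},\qquad \ell_3=\sigma^{-1/20}.
\]

A point $x$ is \emph{hot} if $v(x)\ge(1-\delta)V$. A particle is \emph{cold} if it lands at a point that is not hot. A \emph{germ} has a centre $\zeta$, a size $\ell$, and a window
\[
|x-\zeta|\le R,\qquad R=\min\{\eta(1+\ell),\sigma^{-1/10}\}.
\]
Let $T_0,T_1,T_2,T_3$ be the first clock times at which some germ has size $Km,\ell_1,\ell_2,\ell_3$. Phase I is the period before $T_0$, Phase II runs from $T_0$ to $T_3$, and Phase III follows. In Phase I only, whenever there is a hot point outside all windows, a germ of size $m$ is born. Its centre is specified in Lemma \ref{birth}.

Write $y=\xi-\zeta$ for the position of a later particle relative to the germ. A particle that lands in the window is an \emph{own} particle. It adds its mass to $\ell$, and moves the centre with velocity
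\[
\dot\zeta=\chi(y)=\max\{-1,\min\{y,1\}\},
\]
evaluated on arrival. Let $\Theta_\ell$ be the total displacement of the centre by own particles. Every other particle is \emph{foreign} to the germ, and moves the centre by $\dot\zeta=g(\zeta-\xi)$. A particle in no window is a \emph{background} particle.

In the frame of the germ, $f_s(u)=F_s(\zeta_s+u)$ satisfies $\partial_sf=f'X$, where $X(u)=-g(u-y)+\dot\zeta$. For a foreign particle, \eqref{flow} gives
\begin{equation}\label{for}
|X(u)|\le\tfrac12|u|\,(p(y)+p(u-y)).
\end{equation}

We stop the process at the first violation of any of the following conditions, or in Phase III after $n(T)$ particles.
\begin{itemize}
\item[(A)] Phase I lasts at most $e^{-(1-4\delta^2)V}$, and the cost bounds of Section \ref{s31} hold.
\item[(B)] Each germ has at most $\delta N$ stray particles, as defined in Section \ref{s32}.
\item[(C)] For each germ, $|\Theta_\ell-\Theta_{\ell'}|\le\e\sqrt{1+|\ell-\ell'|}$. Also, for $D\in\{1,2,4,\dots\}$, the own particles with $|y|>\e_1D$ have mass at most $2m$ over any interval of sizes of length $D^2$.
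\item[(D)] Phase II lasts at most $e^{-KV/7}$. Its background particles have influence at most $\delta m$ on every characteristic, and satisfy $\int p(y)\,ds\le\delta m$ for each germ.
\item[(E)] At most one germ reaches size $\ell_2$.
\item[(F)] Every particle in Phase III is an own particle of the germ that reached size $\ell_3$.
\end{itemize}
Deterministic statements below are asserted up to this stopping time, and are proved by induction on the number of particles. Probabilistic estimates refer to the stopped process. We show that, whp, none of the six conditions causes the stop.

\section{Analysis of nucleation}\label{s3}

In this section we show that germs appear, that they are concentrated and far apart, and that they stay concentrated while their size is bounded.

\subsection{The birth of a germ}\label{s31}

The \emph{label} of a point $w$ is the real part of the position of its characteristic at $s=0$. The label of a real point $x$, or of a particle arriving at $x$, is that of $x+i$. In this subsection we identify points and particles with their labels. Let
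\[
k(x)=\frac{1-x^2}{(1+x^2)^2},\qquad k_+=\max\{k,0\}.
\]
Note that $k\le0$ outside $(-1,1)$, and that $1-k_+(x)\ge\min\{x^2,1\}$.

\begin{lemma}\label{lin}
Suppose that each unit interval of labels holds mass at most $2Km$. Then the total influence on any characteristic is $O(Km)$, and the labelling of the line has derivative $1+O(Km)$. At a point with label $x$ and height $h\in[1/2,\eta^3]$,
\[
U=\tau\sum_j\re\,(x-x_j+ih)^{-2}+O(K^2m^2),
\]
where the $x_j$ are the particles, repeated periodically. In particular,
\begin{equation}\label{vlin}
\Big|v(x)-b\sum_jk(x-x_j)\Big|\le\delta^4V .
\end{equation}
\end{lemma}

\begin{proof}
Let $G$ be the largest influence so far. By \eqref{flow}, heights and differences of characteristics have changed by factors $e^{O(G)}$. Compare the given characteristic with the one through $\xi+i$ at the arrival of particle $j$. While $G$ is small, this shows that during particle $j$
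\[
w_s-\xi_s=(x-x_j+ih)(1+O(G+\tau)).
\]
Hence $G\le C\tau\sup_x\sum_j(1+|x-x_j|^2)^{-1}\le CKm$. Since $G$ grows by $O(\tau)$ per particle, this bound persists. Integrating the first equation of \eqref{flow} gives the formula for $U$. Finally, $\eta K^2m^2=2K^2a$ is much smaller than $\delta^4V$ for large $\eta$.
\end{proof}

The \emph{cost} of a Phase I particle landing at $x$ is $((1-5\delta^2)V-v(x))_+$, with $v$ evaluated just before its arrival. The cost of a set of labels is the total cost of its particles. Fix $O(1/\sigma)$ \emph{grid intervals} of length $4\eta^3$, with boundedly many meeting any one of them, such that every interval of length $3\eta^3$ lies in a grid interval. The cost bounds in (A) are the following.
\begin{itemize}
\item Each grid interval has cost at most $(1+2\delta^2)L$.
\item The union of two grid intervals within distance $\sigma^{-1/4}$ of each other has cost at most $3L/2$.
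\item At most $\sigma^{-18\delta^2}$ grid intervals have cost at least $(1-16\delta^2)L$.
\end{itemize}
They hold whp. Indeed, take $h$ in \eqref{expm} to be the cost restricted to one or two grid intervals. The compensator is at most $C\eta^3e^{-\delta^2V}/\tau\le\delta^2L$. So the cost exceeds $xL$ with probability at most $\sigma^{x-\delta^2}$. Union bounds and Markov's inequality give the three statements.

A cold particle costs at least $\delta V/2$, so a grid interval holds at most $2N/\delta$ cold particles. Background particles in Phase I are cold, and a germ in Phase I has size at most $Km$. Together with the separation of germs proved next, this maintains the hypothesis of Lemma \ref{lin}.

\begin{lemma}\label{birth}
The centre of each germ can be chosen so that, at its birth,
\begin{equation}\label{init}
U(\zeta+u)=\re\,(m/u^2)+O(\delta m),\qquad |u|\le\eta^3/2,\quad \im u\ge1/2 .
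\end{equation}
The cold particles which later arrive in Phase I within distance $\eta^3$ of the germ have total mass $O(\delta m)$. There are at most $\sigma^{-18\delta^2}$ germs, and their labels at birth are at least $\sigma^{-1/4}$ apart.
\end{lemma}

\begin{proof}
We use induction on the order of birth. Let $x$ be a hot point outside all windows.

First, $x$ is at distance at least $\eta^3/2$ from every earlier germ. Otherwise consider the particles within distance $1$ of $x$. They are among the stray particles of that germ, or among the $O(\delta N)$ cold particles near it that lie outside its core, by the induction hypothesis and Lemma \ref{small}(i). Then \eqref{vlin} gives $v(x)=O(\delta V)$, a contradiction.

So all particles within distance $\eta^2$ of $x$ are cold. By the pigeonhole principle there is an interval $J$, centred at $x$ and of radius between $\eta^2/2$ and $\eta^2-1$, such that at most $N/\eta$ particles lie outside $J$ and within distance $1$ of it. Let $x_1,x_2,\dots$ be the particles of $J$ in order of arrival. Since $x$ is hot, \eqref{vlin} shows that there are at least $N'=(1-2\delta)N$ of them. On the arrival of $x_j$,
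\[
v(x_j)\le b\sum_{i<j}k_+(x_j-x_i)+\delta^2V .
\]
The first $N'$ particles therefore cost at least
\[
\sum_{j<N'}\big((1-6\delta^2)V-bj\big)+b\sum_{i<j\le N'}\big(1-k_+(x_i-x_j)\big)
\ge(1-16\delta^2)L+b\sum_{i<j\le N'}\min\{|x_i-x_j|^2,1\}.
\]
The first cost bound leaves only $18\delta^2L=9\delta^2bN^2$ for the last term and for all other particles in the grid interval.

By Cauchy--Schwarz, some $x_0$ among the $x_j$ satisfies $\sum_{j\le N'}\min\{|x_j-x_0|,1\}=O(\delta N)$. We take $x_0$ as the centre, and call the particles $x_1,\dots,x_{N'}$ within distance $1$ of it the core. Since $x$ is hot, $|x-x_0|\le2$. Apart from the first $N'$, at most $36\delta N$ cold particles ever arrive in the grid interval during Phase I. Lemma \ref{lin} now gives \eqref{init}. The intervals $J$ of distinct germs are disjoint, so the second and third cost bounds give the separation and the number of germs.

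It remains to note that, in Phase I, the label of the centre stays within $O(Km)$ of $x_0$. This follows from \eqref{for} and Lemma \ref{lin}.
\end{proof}

We record what this says about foreign particles, in all phases.

\begin{lemma}\label{foreign}
\begin{itemize}
\item[(i)] The background particles have influence $O(m/\delta)$ on any characteristic.
\item[(ii)] The particles foreign to a germ, up to the end of Phase II, satisfy $\int p(y)\,ds=O(\delta m)$. They have influence $O(\delta m)$ on any characteristic that stays within distance $\eta^2$ of its centre.
\item[(iii)] The own particles of other germs have $|y|\ge\sigma^{-1/4}/4$. Up to the end of Phase II their mass is at most $2\ell_3$. For the germ that reaches size $\ell_3$, it is at most $\sigma^{-2\gamma}$.
\end{itemize}
\end{lemma}

\begin{proof}
The contributions of background particles are bounded in Phase I by the counts of cold particles above, and in Phase II by (D). The mass bounds in (iii) follow from (E) and the number of germs. By \eqref{flow} and (ii), particles foreign to two germs change the distance between their centres by a factor $1+O(\delta m)$. Their own particles change it by $O(\ell_3)$. This gives the distance bound in (iii), which makes the contribution of other germs to (ii) negligible.
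\end{proof}

\subsection{Growth of a small germ}\label{s32}

Let $\ell\le\ell_*$. We measure positions from $\zeta-\Theta$, a point which is moved only by foreign particles. An own particle then has position $z=y+\Theta$. It is \emph{stray} if it arrives at a size $\ell\le\ell_*$ with
\[
|z|>\rho_\ell:=\rho\,\big(2-(m/\ell)^{1/4}\big).
\]
Constants $C_*$ may depend on $\ell_*$ and $\rho$, but not on $\delta$ or $\eta$.

\begin{lemma}\label{small}
While $\ell\le\ell_*$, the following hold.
\begin{itemize}
\item[(i)] $|\Theta|\le3\rho$, and own particles that are not stray have $|y|\le5\rho\le\e_1$.
\item[(ii)] The maximum of $v$ over the window is at least $\frac\eta{10}\log(1+2\ell)$, and is attained within distance $1/4$ of the centre.
\item[(iii)] The next own particle is stray with conditional probability at most $\exp(-V\sqrt{\ell/m}/C_*)$.
\end{itemize}
\end{lemma}

\begin{proof}
Each own particle moves $\Theta$ towards its position $z$, and the strays have mass at most $\delta m$. This gives (i).

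Let $\tilde f$ be the half-plane Loewner chain, with $1/u$ in place of $g(u)$, which is driven by $0$ for time $m$ and then by the own positions $z$, with strays moved to $0$. It is paused during foreign particles. It satisfies $|\tilde Q(u)|\le C_{\ell_*}/(1+|u|)$. So \eqref{duh}, \eqref{for}, \eqref{init}, (B) and Lemma \ref{foreign}(ii) give
\begin{equation}\label{ideal}
U=\log|\tilde f'|+O_{\ell_*}(\delta m),\qquad |u|\le2R,\quad\im u\ge1/2 .
\end{equation}
Since the error is harmonic, the same bound holds for its derivative at height $1$. Write $U(x)$ for the value at $x+i$.

Comparing $\tilde f$ with the slit map $S_\ell(u)=\sqrt{u^2-2\ell}$ by \eqref{duh}, we get $U(x)=\log|S_\ell'(x+i)|+O_{\ell_*}(\rho\ell+\delta m)$. Moreover,
\[
|S'_\ell(i)|^2=\frac1{1+2\ell},\qquad \frac{|S_\ell'(x+i)|^2}{|S_\ell'(i)|^2}\ge1+\frac{2\ell x^2}{x^2+1+2\ell}.
\]
Fix a small $r_0=r_0(\ell_*)\le1/8$ before choosing $\rho$. Then $U(x)\ge U(0)+\ell/C_*$ for all $x$ in the window with $|x|\ge r_0$, and (ii) follows.

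Near $0$ we linearise. Let $h(r)$ be a small driving function for the backward flow $\dot Z_r=-1/(Z_r-h(r))$, $Z_0=u$. The first variation of $Z_\ell$ at $h=0$ is $-S_\ell(u)^{-1}\int_0^\ell h(r)S_r(u)^{-1}dr$. Differentiating twice in $u$, the first variation of $Z_\ell''/Z_\ell'$ at $u=i$ is $-\int_0^\ell\mathcal K(r)h(r)\,dr$, where
\[
\mathcal K(r)=3a_r^{-5/2}+2a_\ell^{-2}a_r^{-1/2}+a_\ell^{-1}a_r^{-3/2},\qquad a_r=1+2r .
\]
This kernel lies between two positive constants depending on $\ell_*$. Let $z_r$ be the driving function of $\tilde f$ at lag $r$. Taking $h=z-x$, we find for $|x|\le r_0$ that
\[
U'(x)=\int_0^\ell\mathcal K(r)(x-z_r)\,dr+O_{\ell_*}\Big(r_0\int_0^\ell|x-z_r|\,dr+\delta m\Big).
\]
For $r_0$ small, the first error is at most $\frac12\int\mathcal K|x-z_r|\,dr$.

Put $\lambda=\rho(m/\ell)^{1/4}$. All the $z_r$ are at most $\rho_\ell$, and at least half of them are at most $\rho_\ell-\lambda/8$. Also $\ell\lambda\ge\rho m$, which is much larger than $\delta m$. Hence $U'(x)\ge\ell\lambda/C_*$ on $[\rho_\ell-\lambda/C_*,r_0]$, and symmetrically on the left. So $U$ exceeds its minimum by at least $\ell\lambda^2/C_*$ throughout the stray region. Since $\eta\ell\lambda^2=\rho^2V\sqrt{\ell/m}$ and the window has length $O(\eta\ell_*)$, (iii) follows.
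\end{proof}

Let $C_*$ be as in (iii). The strays that a germ receives after any stopping time satisfy
\[
\mathbb E\exp\Big(\frac V{2C_*}\,\#\text{strays}\Big)\le\exp\Big(\sum_{j\ge N}e^{-V\sqrt{j/N}/(2C_*)}\Big)\le e^N .
\]
For fixed $\beta>0$ and large $\eta$ this gives
\begin{equation}\label{stray}
\mathbb P(\#\text{strays}\ge\beta N)\le\sigma^{\beta/(2C_*)} .
\end{equation}
Taking $\beta=\delta$ and summing over at most $\sigma^{-18\delta^2}$ germs shows that (B) holds whp.

\subsection{Existence of a germ}

\begin{lemma}
Condition (A) holds whp.
\end{lemma}

\begin{proof}
Only the duration of Phase I remains to be bounded. Let $T^\sharp$ be the first time at which $\max v\ge(1-2\delta^2)V$, and put $t_0=e^{-(1-\delta^2)V}$.

We realise Phase I by thinning a unit Poisson process of marks (label, time, level). A mark is accepted if its level is below the current rate, which in labels is $(1+O(Km))\tau^{-1}e^v$. Take intervals $J_i$ of length $\delta^2$, spaced $3\eta^2$ apart, and cut $[0,t_0]$ into $N+1$ equal slots. Let $E_i$ be the event that both of the following occur.
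\begin{itemize}
\item For each $j=0,\dots,N$, slot $j$ has a mark in $J_i$ below level $\tau^{-1}\exp((1-\delta^3)bj-\delta^3V)$.
\item Before time $t_0$ there is no mark below level $2\tau^{-1}e^{(1-2\delta^2)V}$ that lies outside $J_i$ and within distance $\eta^2$ of it.
\end{itemize}
These events are independent. Since $\delta^2\ge(N+1)\tau$,
\[
\mathbb P(E_i)\ge2^{-N-1}\exp\Big(-\sum_j\big((1-\delta^2+\delta^3)V-(1-\delta^3)bj\big)_+-\frac{C\eta^2e^{-\delta^2V}}\tau\Big)\ge\sigma^{1-\delta^2}.
\]
So whp some $E_i$ occurs. Suppose that it does and that $T^\sharp>t_0$. Then all particles within distance $\eta^2$ of $J_i$ lie in $J_i$. On $J_i-J_i$ we have $k\ge1-\delta^3$. By \eqref{vlin} and induction on $j$, all the marks in the first item are accepted. This raises $v$ above $(1-2\delta^2)V$, a contradiction. Thus $T^\sharp\le t_0$ whp.

At time $T^\sharp$ the maximum of $v$ is attained at a label $x^\sharp$ within distance $1/4$ of the centre of a germ. By \eqref{stray} with $\beta=\delta^3$, this particular germ whp receives at most $\delta^3N$ further strays. Its other own particles make non-negative contributions to \eqref{vlin} at $x^\sharp$. Foreign particles are at distance at least $\eta/2$ and contribute $O(Km)$. So $v(x^\sharp)\ge(1-3\delta^2)V$ for the rest of Phase I. By the law of large numbers, Phase I whp ends within a further time $C\eta Km\,e^{-(1-3\delta^2)V}$. The total is less than $e^{-(1-4\delta^2)V}$.
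\end{proof}

\section{Analysis of the tip}\label{s4}

In this section we prove (C). We work in the frame of one germ and write $U(u)$ for $U(\zeta+u)$. The backward characteristic $u_r$ is now indexed by the \emph{lag} $r$, measured in own mass. Estimates at a given lag also hold during the foreign particles at that lag. We write $u_r'=\partial u_r/\partial u$.

\subsection{The shape of the tip}

\begin{lemma}\label{char}
Let $\im u\ge1/2$, $|u|\le2\sigma^{-1/10}$ and $r\le\min\{\ell-m,\sigma^{-3/2}\}$. Then
\begin{equation}\label{der}
|u_r'|=\frac{|u|}{|u_r|}\,e^{O(\e\log(2+r))}.
\end{equation}
We have $|u_r|\le C(|u|+\sqrt r)$, and $\im u_r\asymp|u_r|\asymp\sqrt r$ for $r\ge C|u|^2$. If $|u|,r\le B$, then $u_r=S_r(u)+O_B(\e)$ and $u_r'=S_r'(u)+O_B(\e)$.
\end{lemma}

\begin{proof}
Consider first a \emph{block}, meaning a characteristic that starts with $|u|=D\le\e/\sigma$ and runs for lag $r\le D^2/10$. While $D/2\le|u_r|\le2D$, we have the following.
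\begin{itemize}
\item Own particles with $|y|\le2\e D$ satisfy $g(u_r-y)=u_r^{-1}(1+O(\e))$ and $g'(u_r-y)=-u_r^{-2}(1+O(\e))$.
\item By (C), the other own particles have mass $O(m)$. Their fields are bounded.
\item By (C), the motion of the centre due to own particles adds $O(\e D)$ to $u_r$.
\item By \eqref{for} and Lemma \ref{foreign}, foreign particles add $O(\e D)$ to $u_r$ and $O(\e)$ to $\log u_r'$.
\end{itemize}
In the last item, other germs have influence $o(1)$, because the description below keeps $u_r$ at distance at least $\sigma^{-1/4}/C$ from their particles. Gronwall's inequality gives
\[
u_r^2=u^2-2r+O(\e D^2),\qquad \log(u_r'u_r/u)=O(\e).
\]

Now concatenate blocks. A full block sends $q=u^2$ to $q-|q|/5+O(\e|q|)$. While $|\arg q|\le\pi/3$, the modulus $|q|$ decreases geometrically. The region $\pi/3\le|\arg q|\le2\pi/3$ is crossed in boundedly many blocks. The sector $|\arg q|\ge2\pi/3$ is never left, and there $|q|$ increases geometrically. It is reached by lag $C|u|^2$. Since $|q|\ge1/4$ throughout, lag $r$ contains $O(\log(2+r))$ blocks. All the assertions follow.
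\end{proof}

Below, $\beta>0$ is a small absolute constant and $B$ a large one, both chosen before $\e$. Put $\omega(x)=\min\{x^2,1\}+\log_+(|x|/\eta)$.

\begin{lemma}\label{shape}
Let $\ell\ge\ell_*/2$. Then $U(u)=\log|u|+\mathrm{const}+O(\beta)$ for $|u|\le B$ and $\im u\ge1/2$. The function $U(\cdot+i)$ has a unique minimiser $x_*=O(\beta)$ in the window. There, $\Psi(x)=U(x_*+x+i)-U(x_*+i)$ satisfies
\begin{equation}\label{env}
\omega(x)/C\le\Psi(x)\le Cx^2 .
\end{equation}
If $\ell\le\ell_3$, then $U(i)\le-\frac1{10}\log(1+2\ell)$, and $U(x+i)\ge-\log\ell$ in the window.
\end{lemma}

\begin{proof}
We use $U_{\rm now}(u)=U_{\text{lag }r}(u_r)+\log|u_r'|$. Take $r=B^2/\beta$ and $\e$ small. The points $u_r$ with $|u|\le B$ then all equal $i\sqrt{2r}\,(1+O(\beta))$. So Lemma \ref{char} and \eqref{koebe} give the first assertion. The error is harmonic, so its derivatives are also $O(\beta)$ at heights $\ge3/4$ and for $|u|\le B-1$.

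For $|x|\ge1$ in the window, follow $x+i$ and $i$ back for lag $r=\min\{Cx^2,\ell-m\}$. If $r=Cx^2$, the endpoints are a bounded hyperbolic distance apart. Then \eqref{der} and \eqref{koebe} give $U(x+i)-U(i)\ge\frac12\log|x|-C$. Otherwise we have reached the birth, where $U=O(1)$ by Lemma \ref{lin}. In that case \eqref{der} gives $U(x+i)-U(i)\ge\frac14\log\ell-C$. Since $B$ and $\ell_*$ are large and $\ell\ge|x|/(2\eta)$, this proves the lower bound in \eqref{env}. The upper bound is \eqref{koebe}. The last two assertions follow from \eqref{der} with $r=\ell-m$.
\end{proof}

\subsection{Dependence on the past}

A \emph{history} means the evolution of a germ up to just before an own particle, as it can occur before the stopping time. We also admit the mirror images of these, and the \emph{straight} history, which is an exact slit with all $y=0$ and no foreign particles. Lemmas \ref{char} and \ref{shape} hold for all of them. For a large absolute constant $C_1$, define the metric
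\[
d(y,\tilde y)=\min\{|\psi(y)-\psi(\tilde y)|,C_1\},\qquad\psi(y)=y+C_1y|y|.
\]

\begin{lemma}\label{lip}
There are weights $\kappa_j\asymp\tau(1+j\tau)^{-7/5}$, with $\sum_j\kappa_j\le0.85$, such that the following holds. Take two histories of the same size $\ell\ge\ell_*$, and let $n\tau\le\min\{\ell-m,\sigma^{-3/2}\}$. List their last $n$ own positions as $y_j$ and $\tilde y_j$, most recent first. Put
\[
H=\sum_{j\le n}\kappa_j\,d(y_j,\tilde y_j),\qquad E=(1+n\tau)^{-9/10}+\int p(y)(1+r)^{-9/10}\,ds,
\]
where the integral is over the foreign particles of the first history at lags $r\le n\tau$. Define $\tilde E$ likewise. Then
\[
|x_*-\tilde x_*|\le H+C(E+\tilde E),\qquad|\Psi-\tilde\Psi|(x)\le Cx^2(1+|x|)^6(H+E+\tilde E)\quad(|x|\le R/2).
\]
\end{lemma}

\begin{proof}
Run the two histories with their own particles synchronised, pausing each during the foreign particles of the other. Differentiating \eqref{duh} in $u$ gives
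\begin{equation}\label{duh2}
(Q-\tilde Q)(u)=u_{n\tau}'\,(Q-\tilde Q)_{\text{lag }n\tau}(u_{n\tau})+\int u_r'\,\mathcal S(u_r)\,ds,\qquad\mathcal S=(Y\tilde Q+Y')' .
\end{equation}
Put $h=\im u_r$. Lemma \ref{char} gives
\[
|u_r'|\le C|u|(1+r)^{1/10}/h,\qquad 1+r\le C|u|^2h^2,\qquad|u_r|\le C|u|h .
\]
By \eqref{koebe}, the first term of \eqref{duh2} is at most $C|u|^3(1+n\tau)^{-9/10}$.

For a foreign particle, $p(u_r-y)\le C|u|^2p(y)$. So \eqref{for} and \eqref{koebe} give $|\mathcal S|\le C|u|^3p(y)/h$, and hence $|u_r'\mathcal S|\le C|u|^6p(y)(1+r)^{-9/10}$.

For a pair of own particles, $|\mathcal S|\le C\min\{|y-\tilde y|,1\}/h^2$. Hence
\begin{equation}\label{crude}
|u_r'\mathcal S|\le C|u|^4(1+r)^{-7/5}\min\{|y-\tilde y|,1\}.
\end{equation}
Altogether,
\begin{equation}\label{Qb}
|(Q-\tilde Q)(u)|\le C|u|^6(H+E+\tilde E).
\end{equation}

We need the sharp constant at $u=x_*+i$. Fix a large absolute $r_1$, before choosing $\beta$ and $B$. For $r\le r_1$ and $|y|,|\tilde y|\le1$, we have near $u_r$
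\[
Y(w)=(y-\tilde y)\big(1-w^{-2}+O(|y|+|\tilde y|+\beta)\big),\qquad\tilde Q(w)=w^{-1}+O(\beta).
\]
The term $1$ comes from the motion of the frame. To leading order, $\mathcal S(w)=-(y-\tilde y)(w^{-2}+3w^{-4})$. By Lemma \ref{char}, $u_r$ and $u_r'$ are within $O_{r_1}(\beta)$ of $i(1+2r)^{1/2}$ and $(1+2r)^{-1/2}$. Therefore
\[
u_r'\mathcal S=(y-\tilde y)\big(k_0(r)+O_{r_1}(|y|+|\tilde y|+\beta)\big),\qquad k_0(r)=(1+2r)^{-3/2}-3(1+2r)^{-5/2}.
\]
The kernel $k_0$ has integral zero and changes sign only at $r=1$. Thus
\[
\int_0^\infty|k_0|\,dr=2\big(3^{-1/2}-3^{-3/2}\big)=\frac4{3\sqrt3}<0.77 .
\]

Since $\tilde U''=1+O(\beta)$ between the two minimisers, $|x_*-\tilde x_*|\le(1+C\beta)|(Q-\tilde Q)(x_*+i)|$. So we may take $\kappa_j=\tau\kappa(j\tau)$, where
\[
\kappa(r)=(1+C\beta)|k_0(r)|+C_{r_1}\beta\,1_{r\le r_1}+\big(\tfrac1{100}+C\,1_{r>r_1}\big)(1+r)^{-7/5}.
\]
Lags beyond $r_1$ are covered by \eqref{crude}. For $C_1$ large, the term with $\frac1{100}$ absorbs the errors $O_{r_1}(|y|+|\tilde y|)$, and also the pairs in which $|y|$ or $|\tilde y|$ exceeds $1$. For $r_1$ large and $\beta$ small, $\sum_j\kappa_j\le0.85$.

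Finally, $\Psi-\tilde\Psi$ vanishes to second order at $0$. Its second derivative is bounded using \eqref{Qb}, Cauchy's estimate, \eqref{koebe} and the bound on $x_*-\tilde x_*$.
\end{proof}

Compare a history of size $\ell\ge\ell_*$ with the straight one, taking $n\tau=\ell_*/2$. By (C) with $D=1$, and Lemma \ref{foreign}(ii),
\begin{equation}\label{xstar}
|x_*|\le0.85\,\e_1(1+C_1\e_1)+Cm+C\ell_*^{-9/10}\le0.9\,\e_1 .
\end{equation}
The next own particle is $x_*+Z$, where $Z$ has density proportional to $e^{-\eta\Psi}$. By \eqref{env}, for $j\le10$ and $D\ge1$,
\begin{equation}\label{mom}
\mathbb E|Z|^j\le C\eta^{-j/2},\qquad\mathbb P(|x_*+Z|>\e_1D)\le e^{-\e_1^2\eta/C}D^{-2}.
\end{equation}

\subsection{Fluctuations of the direction}

We use Freedman's inequality \cite{F}: a martingale $M$ started from $0$, with increments bounded by $\Lambda$ and total conditional variance at most $\Sigma$, satisfies $\mathbb P(|M_n|\ge x)\le2\exp(-x^2/(2\Sigma+2\Lambda x))$.

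\begin{lemma}\label{steer}
Condition on the past up to a moment at which a germ has size $\ell\ge\ell_*$, and let $r,x>0$. The probability that the germ reaches size $\ell+r$ and
\[
|\Theta_{\ell+r}-\Theta_\ell|>C(1+r)^{1/10}+Cr\sigma^{4/3}+x
\]
is at most $2\exp\big(-x^2/(C\tau(r/\eta+x))\big)$.
\end{lemma}

\begin{proof}
We build an auxiliary chain which is exactly symmetric, is contracting for all pasts, and has nearly the same transition laws as the germ. Let $n=r/\tau$. For $0\le j<n$, apply Lemma \ref{lip} to histories of size $\ell+j\tau$, looking back $\min\{j,\sigma^{-3/2}/\tau\}$ steps.

For $\mathbf y\in\mathbb R^j$ put
\[
\bar x(\mathbf y)=\inf_{\mathfrak h}\big\{x_*^{\mathfrak h}+H(\mathbf y,\mathbf y^{\mathfrak h})+CE^{\mathfrak h}\big\},
\]
where $\mathfrak h$ runs over the histories of this size and $\mathbf y^{\mathfrak h}$ lists their last $j$ own positions. Clip $\bar x$ to $[-\e_1,\e_1]$ and replace it by its odd part. The result is $1$-Lipschitz for $H$. By Lemma \ref{lip}, \eqref{xstar} and the mirror symmetry of the set of histories,
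\[
|\bar x(\mathbf y^{\mathfrak h})-x_*^{\mathfrak h}|\le CE^{\mathfrak h}.
\]
Define $\bar\Psi(x;\mathbf y)$ for $|x|\le R/2$ in the same way, using the factor $Cx^2(1+|x|)^6$. Clip it between the bounds in \eqref{env}, and average it with $\bar\Psi(-x;-\mathbf y)$. The auxiliary chain takes the step $\bar x(\mathbf y)+Z$, where $Z$ has density proportional to $e^{-\eta\bar\Psi(\cdot;\mathbf y)}$.

Let $\mathcal W$ be the Wasserstein distance for $d$. Suppose two potentials obey \eqref{env} and differ by at most $\Lambda x^2(1+|x|)^6$. Interpolating between them and using the moment bounds in \eqref{mom}, their normalised densities $\pi,\tilde\pi$ satisfy
\[
\int\min\{|x|,1\}\,|\pi-\tilde\pi|\,dx\le C\Lambda\eta\cdot\eta^{-3/2}.
\]
This bounds $\mathcal W$ up to a constant. Changing $\bar x$ by $\lambda$ costs at most $(1+3C_1\e_1)|\lambda|$ in $\mathcal W$. So the auxiliary transition laws satisfy
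\begin{equation}\label{dob}
\mathcal W\big(P(\mathbf y),P(\tilde{\mathbf y})\big)\le\big(1+3C_1\e_1+C\eta^{-1/2}\big)H\le\sum_i\bar\kappa_i\,d(y_i,\tilde y_i),\qquad\sum_i\bar\kappa_i\le0.9 .
\end{equation}
In the same way, the true law of the next own particle is within $\mathcal W$-distance $CE$ of $P(\mathbf y)$. Here the restriction to $|Z|\le R/2$ costs at most $(1+\ell+j\tau)^{-2}+\sigma^2\le CE$, by \eqref{env}.

Let $\Gamma_j(\mathbf y)$ be the expectation of $\tau\sum\chi(y)$, summed over all $n$ steps of the auxiliary chain, given its first $j$ steps. By symmetry, $\Gamma_0=0$. Change the $j$th step from $y$ to $\tilde y$, and couple the later steps optimally. By \eqref{dob}, the expected distances sum to at most $10\,d(y,\tilde y)$. So $\Gamma_j$ is $10\tau$-Lipschitz for $d$ in the latest step.

Now evaluate $\Gamma_j$ along the true own particles, so that $\Gamma_n=\Theta_{\ell+r}-\Theta_\ell$. Condition on the history just before each own particle. Each increment has conditional mean at most $C\tau E$ in absolute value. By Lemma \ref{foreign}(ii), these means sum to at most $C(1+r)^{1/10}+Cr\sigma^{4/3}$. The centred increments are bounded by $C\tau$, and have conditional variance at most $C\tau^2/\eta$ by \eqref{mom}. Freedman's inequality completes the proof.
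\end{proof}

\begin{lemma}
Condition (C) holds whp.
\end{lemma}

\begin{proof}
Sizes up to $\ell_*$ are covered by Lemma \ref{small}(i) and (B). For larger sizes there are at most $\sigma^{-6}$ choices of germ, interval and $D$. It therefore suffices to bound each failure probability by $\sigma^{10}$.

By \eqref{mom}, the probability that $N$ out of $D^2/\tau$ consecutive own particles have $|y|>\e_1D$ is at most
\[
\big(3m^{-1}e^{-\e_1^2\eta/C}\big)^N\le\sigma^{10},
\]
because $\eta N=VL/a$. This gives the second part of (C).

For the first part, take $x=\e\sqrt r/8$ in Lemma \ref{steer}. The exponent is at least $L\min\{\e^2\eta,\e\sqrt r\}/(Ca)$. So there is an $r_2=r_2(\e,A)$ such that, for $r_2\le r\le2T\sigma^{-2}$, we have $|\Theta_{\ell+r}-\Theta_\ell|\le\e\sqrt r/4$ except with probability $\sigma^{10}$. For $r\le r_2$, the second part of (C) bounds the increment by $\e_1r+2m(1+r)\le\e/4$, once $\e_1$ is small in terms of $r_2$.
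\end{proof}

\section{Selection of a single germ}\label{s5}

In this section we show that Phase II is too short for the background to matter, and that it has a clear winner.

By Lemmas \ref{small}(ii) and \ref{shape}, a germ of size $\ell\le\ell_3$ receives own particles at rate at least $(1+2\ell)^{\eta/10}/(C\eta\tau)$. Select a germ of size $\ell\ge Km$ at a stopping time. The remaining duration of Phase II is then dominated by a sum of independent exponential variables, with mean at most $C(1+2\ell)^{1-\eta/10}$ and variance $O_\eta(\tau)$. By the inequalities of Chebyshev and Markov, whp
\begin{equation}\label{times}
T_3-T_0\le e^{-KV/7},\qquad T_3-T_1\le\ell_1^{-\eta/20}\le\sigma^3,\qquad T_3-T_2\le\ell_2^{-\eta/20}.
\end{equation}
If the process stops before $T_3$, these bounds hold with the stopping time in place of $T_3$.

\begin{lemma}\label{bg}
Condition (D) holds whp, and whp the total mass at time $T_3$ is at most $2/\sigma$.
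\end{lemma}

\begin{proof}
We first show that $v\le CV/\delta$ outside the windows in Phase II. By \eqref{flow}, it suffices to show that the total influence on the characteristic through such a point $x+i$ is $O(m/\delta)$. For background particles this is Lemma \ref{foreign}(i). Germs other than the nearest have influence $o(1)$.

For the nearest germ, $R=\eta(1+\ell)$. Its own particles displace the characteristic by $O(1+\ell)$ in its frame, and foreign particles change $|u_r|$ by a factor close to $1$. So $|u_r|\ge R/2$ back to the birth. Own particles with $|y|\le R/4$ have influence $O(\ell/R^2)\le m$. The others have mass at most $2m$, by (C). This proves the claim.

Fix a characteristic by its position at time $T_0$, and follow it forward while its height is at least $1/4$. Apply \eqref{expm} to background particles with $h=\lambda p(w-x)$, where $\lambda=KV/C$ is chosen so that $h\le KV/16$. The compensator is at most
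\[
C\lambda\tau^{-1}\exp(KV/16+CV/\delta-KV/7)\le L .
\]
So, except with probability $\sigma^{19}$, the influence is at most $C\tau L/(KV)=O(m/K)$, which is much smaller than $\delta m$.

Take a union bound over a $\sigma^4$-net of starting points. This covers all characteristics, since by \eqref{flow} the flow expands distances by at most $C\sigma^{-2}$. The same argument with $h=\lambda p(y)$ bounds $\int p(y)\,ds$ for each germ.

Finally, the background mass is $O(m/(\delta\sigma))$ in Phase I. In Phase II it is whp at most $Ce^{-KV/8}/\sigma$. The own mass is at most $2\ell_3$.
\end{proof}

\begin{lemma}
Condition (E) holds whp.
\end{lemma}

\begin{proof}
Start from the state at time $T_1$. For each germ, define an \emph{isolated} process in which only the own particles of that germ are added. Take these processes to be independent.

We couple them with the true process up to $T_3$, giving each germ the same arrival times and relative positions. The total background rate is at most $\sigma^{-2}$. So by \eqref{times}, whp no background particle arrives in this period.

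While the coupling holds, the true and isolated maps of a germ differ only through the particles of other germs. Apply \eqref{duh} with \eqref{for}, \eqref{koebe} and Lemma \ref{foreign}(iii). In the window, the two values of $U$ differ by
\[
O\big(\ell_3\cdot\sigma^{-1/10}\cdot\sigma^{1/2}\big)=O(\sigma^{7/20}).
\]
The rates therefore agree up to a relative error $O(\eta\sigma^{7/20})$. At most $2\ell_3/\tau$ particles are involved, so the coupling succeeds whp.

Consider the time at which an isolated germ reaches size $\ell_2$. It is the sum of the germ's first holding time and an independent variable. By Lemma \ref{shape}, or \eqref{ideal} for small germs, that holding time has rate at most $\sigma^{-1}\ell_1^\eta$. So the time has density at most $\sigma^{-1}\ell_1^\eta$. The probability that some two of these independent times lie within $\ell_2^{-\eta/20}$ of each other is at most
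\[
2\sigma^{-2}\ell_1^\eta\ell_2^{-\eta/20}=2\sigma^{-2+\gamma\eta/25}\to0 .
\]
By \eqref{times}, whp no second germ reaches size $\ell_2$ before $T_3$.
\end{proof}

\section{Convergence of the whole cluster}\label{s6}

It remains to follow the winning germ to macroscopic size. We work in its frame. Constants $C_T$ may depend on $T$ and $\e$, and $|u|$ denotes distance on the cylinder $\mathbb C/(2\pi/\sigma)\mathbb Z$.

\begin{lemma}
In Phase III, $U(x+i)-U(i)\ge L/50$ whenever $|x|\ge\ell_3$. Consequently (F) holds whp.
\end{lemma}

\begin{proof}
Follow the characteristics from $u=x+i$ and $u=i$ back to the birth of the germ, where $|U|\le C_T$. We claim that along either of them
\begin{equation}\label{glob}
\log|u_r'|=\log|u/u_r|+O((\e+\gamma)L).
\end{equation}
Two things differ from Lemma \ref{char}.

First, $|u_r|$ may be of order $1/\sigma$. While $|u_r|\ge\e/(C\sigma)$, own particles have $p(u_r-y)\le C_T\sigma^2$. They then have influence at most $C_T$, and $\log|u_r|$ varies by at most $C_T$. From the first moment at which $|u_r|$ is below this level, the block decomposition applies. It continues until the birth, or until the height is of order $1/\sigma$. Since heights increase along backward characteristics, this happens only once. There are $O(L)$ blocks.

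Second, the characteristic may pass near other germs. This requires $|u_r|\ge\sigma^{-1/5}$. Their particles have total mass at most $\sigma^{-2\gamma}$, so they displace $u_r$ by $O(\sigma^{-2\gamma})$, which is negligible in a block of that size. By \eqref{flow}, once they have accumulated influence $G$, the height is at least $e^G/2$. The influence then grows at rate at most $C(e^{-2G}+\sigma)$. Their total influence is therefore $O(\gamma L)$. This proves \eqref{glob}.

At the birth, $|u_r|\le C_T(|u|+\sqrt\ell)$, and for $u=i$ also $|u_r|\ge\sqrt\ell/C_T$. Since $\ell\ge\ell_3$,
\[
U(x+i)-U(i)\ge\log\frac{|x|\sqrt\ell}{|x|+\sqrt\ell}-O((\e+\gamma)L)\ge\frac L{40}-O((\e+\gamma)L)\ge\frac L{50}.
\]
The window contains $[-\ell_3,\ell_3]$. So each of the at most $T/c$ particles misses it with conditional probability at most $C\eta\sigma^{\eta/50-1}$, and a union bound gives (F).
\end{proof}

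We have shown that whp the process reaches $n(T)$ particles without violating any of (A)--(F). We can now prove the main result.

\begin{theorem}\label{main}
For every $A>0$ there is an $\eta_0$ such that the following holds for all $\eta\ge\eta_0$ and $T>0$. Let $c\to0$ with $\sigma\sim A\sqrt{c\log c^{-1}}$, and put $\vartheta=\theta_{n(T)}$. Then $\vartheta$ is uniformly distributed, and whp
\begin{equation}\label{angles}
|e^{i\theta_n}-e^{i\vartheta}|\le(\log c^{-1})^{-1/5}\qquad\text{for all }\sigma/c<n\le n(T).
\end{equation}
For every $r>1$,
\[
\sup_{t\le T}\ \sup_{|z|\ge r}\big|\Phi_{n(t)}(z)-e^{i\vartheta}f_{(t)}(e^{-i\vartheta}z)\big|\to0
\]
in probability. For each $t\le T$, the Hausdorff distance between $K_{n(t)}$ and $\{|z|\le1\}\cup e^{i\vartheta}(1,1+d(t)]$ tends to $0$ in probability.
\end{theorem}

\begin{proof}
The law of $\vartheta$ is uniform by rotation invariance. By Lemma \ref{bg}, whp Phase III begins after at most $2/(\sigma\tau)=\sigma/c$ particles. From then on every particle lands within $\sigma^{-1/10}$ of the centre of the winning germ, and that centre moves only through $\Theta$.

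Condition on the past at time $T_3$. Apply Lemma \ref{steer} with $x=\sigma^{-1}L^{-1/4}$, at $L$ equally spaced values of $r\le2T\sigma^{-2}$. Each failure probability is at most $2\exp(-\sqrt L/C_{T,A})$. Condition (C) controls $\Theta$ between consecutive values. So whp the centre moves by $O(\sigma^{-1}L^{-1/4})$ during Phase III. Multiplying by $\sigma$ to return to angles gives \eqref{angles}.

The first $\sigma/c$ particles have total capacity $\sigma\to0$. So the Loewner driving function of $\Phi_n$, rotated by $-\vartheta$, tends to the constant $1$ in $L^1[0,T]$, in probability. Gronwall's inequality for the backward flow in $\{|z|\ge r\}$ gives the convergence of the maps.

By Carath\'eodory's kernel theorem, every compact set in the complement of the limit is eventually disjoint from the rotated cluster, and every boundary point of the limit is approached by that cluster. Since the cluster contains the closed unit disk, the Hausdorff convergence follows.
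\end{proof}

\end{document}
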